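\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\noindent\textit{Proof of Claim \theclaim:}}{\hfill$\lrcorner$\par\smallskip}

\newcommand{\cost}{\mathsf{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

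\title{Excluding a planar induced minor yields\\ dominated balanced separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gartland and Lokshtanov conjectured an induced analogue of the Grid Minor Theorem: a graph that excludes a fixed planar graph as an induced minor has a balanced separator formed by a bounded number of closed neighborhoods. We prove this conjecture for every planar graph and for arbitrary vertex weights. Along the way, we prove the induced Menger conjecture in these graphs, in a stronger form that allows each path to have its own pair of terminal sets.
\end{abstract}

\section{Introduction}

The Grid Minor Theorem of Robertson and Seymour~\cite{RS} can be read as a statement about separators. Given nonnegative weights on the vertices of a graph $G$, call a set $S$ a \emph{balanced separator} if no component of $G-S$ carries more than half of the total weight. The theorem says that $H$-minor-free graphs have balanced separators of bounded size exactly when $H$ is planar.

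An \emph{induced minor} of $G$ is a graph obtained from an induced subgraph of $G$ by contracting edges. Classes that exclude an induced minor can contain all cliques, so the size of a separator is the wrong measure for them. A better one is the number of closed neighborhoods needed to cover it. A class admits \emph{$k$-dominated balanced separators} if each of its graphs has, for each weight function, a balanced separator $N[X]$ with $|X|\le k$.

\paragraph{Excluding a planar induced minor.}
Gartland and Lokshtanov predicted that, with this measure, planarity is again the dividing line; see~\cite{Gartland}.

\begin{conjecture}[Gartland--Lokshtanov]\label{conj}
If $H$ is planar, then for some constant $k_H$ the $H$-induced-minor-free graphs admit $k_H$-dominated balanced separators.
\end{conjecture}

Grids show that the statement is false for every nonplanar $H$. The conjecture came with an algorithmic companion, which predicted efficient algorithms for independent sets and $3$-colorings in the same classes. Bonnet and Chang~\cite{BC} and Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, and Rz\k{a}\.zewski~\cite{CMPR} refuted the companion. Both papers leave Conjecture~\ref{conj} open, and the second one asks about it already for trees.

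\paragraph{Earlier work.}
Conjecture~\ref{conj} is known for paths and cycles~\cite{CPPT}, fans and wheels~\cite{CGKM}, heeled caterpillars~\cite{CMPR}, and several other graphs $H$; see~\cite{MRS}. For arbitrary planar $H$, it holds in host graphs of bounded degree~\cite{Korhonen}, and it holds with a polylogarithmic bound in host graphs without a large induced star~\cite{CCPR}. For unrestricted $n$-vertex hosts, Filtser, Karol, Le, and Lehner~\cite{FKLL} recently obtained separators dominated by $\Oh_H(\sqrt{n\log n})$ vertices, without assuming that $H$ is planar.

A recurring obstacle is the lack of an induced version of Menger's theorem. The \emph{induced Menger conjecture} asks for either many pairwise disjoint and nonadjacent $A$--$B$ paths, or few closed neighborhoods that meet all $A$--$B$ paths. It is known in sparse classes, such as graphs of bounded degree~\cite{GKL,HNST}. For two paths, it is known with a ball of bounded radius in place of the neighborhoods~\cite{AHJKW}.

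\subsection*{Our results}

\paragraph{Dominated balanced separators.}
We prove Conjecture~\ref{conj} in full.

\begin{theorem}\label{thm:main}
For every planar graph $H$ there is an integer $k_H$ with the following property. For every $H$-induced-minor-free graph $G$ and every $w\colon V(G)\to\mathbb{R}_{\ge0}$, some set $X$ of at most $k_H$ vertices makes $N[X]$ a balanced separator of $(G,w)$.
\end{theorem}

Thus an induced-minor-closed class admits $\Oh(1)$-dominated balanced separators if and only if it omits a planar graph. For comparison, the coarse grid conjecture, which concerns fat minors, is false~\cite{AD}.

\paragraph{An induced Menger theorem.}
Say that two vertex sets \emph{touch} if they intersect or are joined by an edge. The main ingredient of the proof is the following.

\begin{theorem}\label{thm:menger}
For every planar graph $H$ and every $p$ there is $K$ with the following property. Let $G$ be $H$-induced-minor-free and let $A_1,B_1,\dots,A_p,B_p\subseteq V(G)$. Then either there are pairwise non-touching paths $Q_1,\dots,Q_p$, where $Q_i$ joins $A_i$ to $B_i$, or there are $i\in[p]$ and a set $X$ of at most $K$ vertices such that $N[X]$ meets every $A_i$--$B_i$ path.
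\end{theorem}

When all the pairs are equal, this is the induced Menger conjecture for $H$-induced-minor-free graphs.

\paragraph{Outline of the proof.}
Theorem~\ref{thm:menger} is comparatively easy if the terminal sets cannot be separated even by few balls of large radius. We reduce to this case by deleting vertices, in a bounded number of rounds. In each round, the cheapest cuts made of balls give a partition of the graph whose quotient has bounded degree. This lets us lower the degrees near all these cuts at once, while the number of neighborhoods needed to separate the terminals drops only by a constant factor. The loss is controlled by a VC-dimension argument.

Theorem~\ref{thm:menger}, slightly strengthened, shows that the neighborhood of any shortest path can be cut off from the heavy component by few closed neighborhoods. From this we deduce that a bounded number of stars touch every connected set that lies in the heavy component and is expensive to cut off. If Theorem~\ref{thm:main} failed, such stars could be found even after deleting any few neighborhoods. We then obtain many pairwise non-touching systems of such stars, and the same VC-dimension argument produces $H$.

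\paragraph{Organization.}
Section~\ref{sec:prelims} fixes notation and states the results that we cite. Section~\ref{sec:stars} contains the tools concerning stars. Theorems~\ref{thm:menger} and~\ref{thm:main} are proved in Sections~\ref{sec:menger} and~\ref{sec:dbs}. Section~\ref{sec:conclusion} lists two open problems.

\section{Preliminaries}\label{sec:prelims}

Graphs are finite and simple. We identify paths and components with their vertex sets, and a path may consist of one vertex. A vertex set is \emph{connected} if it is nonempty and induces a connected subgraph. We write $B_G(X,r)$ for the set of vertices at distance at most $r$ from $X$, and $N_G[X]=B_G(X,1)$. Subscripts are omitted when the graph is clear. A \emph{star} with \emph{center} $y$ is a set $O$ with $y\in O\subseteq N[y]$. A \emph{geodesic} is a shortest path between its ends. It has at most $2r+1$ vertices in any ball of radius $r$.

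All our induced minors are found through the next observation.

\begin{observation}\label{obs:model}
Suppose that $G$ has pairwise non-touching connected sets $C_v$, $v\in V(H)$, and pairwise non-touching connected sets $P_e$, $e\in E(H)$, such that $P_e$ touches $C_v$ exactly when $v\in e$. Then $H$ is an induced minor of $G$.
\end{observation}
\begin{proof}
For each edge $e=uv$, take a shortest $C_u$--$C_v$ path in $G[C_u\cup P_e\cup C_v]$. Adding the interior of each such path to the set of one end of $e$ gives an induced minor model of $H$.
\end{proof}

From now on, $H$ is a fixed planar graph with $h$ vertices, and $\cG$ is the class of $H$-induced-minor-free graphs. We may assume that $H$ has an edge. All constants may depend on $H$.

Besides standard tools, we use three results. The first says that $\cG$ has bounded asymptotic dimension. It is proved in~\cite{HIMW} for every excluded string graph, and planar graphs are string graphs. An \emph{$r$-component} of $U\subseteq V(G)$ is a component of the graph on $U$ that joins vertices at distance at most $r$ in $G$.

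\begin{theorem}[Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW}]\label{thm:asdim}
There are an integer $\delta$ and a function $\varphi$ such that for all $G\in\cG$ and $r\ge1$, the set $V(G)$ is a union of sets $U_0,\dots,U_\delta$ whose $r$-components have diameter at most $\varphi(r)$, measured in $G$.
\end{theorem}

The second is stated in~\cite{Korhonen} for grids. Every planar graph is an induced minor of a grid.

\begin{theorem}[Korhonen~\cite{Korhonen}]\label{thm:korhonen}
For every $\Delta$, the graphs in $\cG$ of maximum degree at most $\Delta$ have bounded treewidth.
\end{theorem}

An \emph{outer measure} on $G$ is a monotone subadditive function $\mu\colon2^{V(G)}\to\mathbb{R}_{\ge0}$ with $\mu(\emptyset)=0$.

\begin{theorem}[Davies, Rz\k{a}\.zewski, Spalding-Jamieson, and Walczak~{\cite[Theorem~3.1]{DRSW}}]\label{thm:drsw}
For every graph $H_0$ there is $\eta>0$ with the following property. Let $G$ be a connected $H_0$-induced-minor-free graph with an outer measure $\mu$, and let $r\ge1$. Then some ball of radius $11r$ has measure at least $\eta\mu(V(G))$, or two sets of measure at least $\eta\mu(V(G))$ are at distance more than $r$.
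\end{theorem}

\section{Stars}\label{sec:stars}

\subsection{Connected sets attached to many stars}

The proof of our first lemma combines the minimax theorem with the double sampling argument for $\varepsilon$-nets~\cite{HW}, in the spirit of Ding, Seymour, and Winkler~\cite{DSW}. The difference is that the VC-dimension is bounded only on sets that take few vertices from each star.

\begin{lemma}\label{lem:ports}
There is an integer $T$ with the following property. Let $O_1,\dots,O_T$ be pairwise non-touching stars in $G\in\cG$, with centers $y_1,\dots,y_T$. Let $\cL$ be a family of connected sets that avoid $N[\{y_1,\dots,y_T\}]$ and touch every $O_i$. Suppose that $\cL$ is partitioned into classes so that members of different classes do not touch. Then there is a set $U\subseteq\bigcup_iO_i$ with $|U|\le T$ such that at most $T$ classes have a member not touching $U$.
\end{lemma}
\begin{proof}
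Let $\varepsilon=1/(2h^4)$, let $m$ be sufficiently large in terms of $h$, and put $T=hm+m/\varepsilon+2^{m+1}h^2$. Suppose that no suitable $U$ exists. Form $m$ disjoint groups of $h$ stars.

Fix a group and index its stars by $V(H)$. A \emph{test} is either a vertex of one of these stars or a class. It \emph{hits} $L\in\cL$ if it is a vertex touching $L$ or the class of $L$. We claim that some distribution on tests hits each $L\in\cL$ with probability at least $2\varepsilon$. Otherwise, the minimax theorem gives a distribution on $\cL$ that each test hits with probability less than $2\varepsilon$. For each $e=uv\in E(H)$, draw $L_e$ independently from it, and assign three tests to $e$: the class of $L_e$, and neighbors of $L_e$ in $O_u$ and in $O_v$, chosen as functions of $L_e$. Since $3|E(H)|^2\cdot2\varepsilon<1$, with positive probability no test of an edge $e$ hits $L_f$ for any $f\ne e$. Let $C_v$ consist of the center of $O_v$ and the tests chosen in $O_v$. The sets $C_v$ and $L_e$ then contradict Observation~\ref{obs:model}. This proves the claim.

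In each group, discard the at most $1/\varepsilon$ classes of probability at least $\varepsilon$, and condition on the test being a vertex. Each group $g\in[m]$ now has a random vertex that touches every remaining member of $\cL$ with probability at least $\varepsilon$. Draw two copies $x_g,x'_g$ of it, all independently. The \emph{trace} of $L$ is the set of sampled vertices that touch $L$. A trace is \emph{popular} if members of at least $h^2$ classes have it. Let $\mathcal{E}$ be the event that some popular trace contains no $x_g$ and at least $\varepsilon m/2$ of the $x'_g$.

Condition on $x_1,\dots,x_m$. By our assumption, there are $2^{m+1}h^2$ remaining members, from distinct classes, that touch no $x_g$. As $m$ is large, each of them touches at least $\varepsilon m/2$ of the $x'_g$ with probability at least $3/4$. By Markov's inequality, with probability at least $1/2$ half of them do so, and then $h^2$ of those share a trace. Hence $\Pr[\mathcal{E}]\ge1/2$.

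Now condition on the unordered pairs $\{x_g,x'_g\}$ instead. This fixes the popular traces, and they shatter no set of $2h$ vertices. Indeed, such a set has $h$ vertices from distinct groups, and these are pairwise nonadjacent. Identify them with $V(H)$. For each edge of $H$ we could choose a member of $\cL$ that touches exactly its two ends among them, using distinct classes for distinct edges, contrary to Observation~\ref{obs:model}. By the Sauer--Shelah lemma, there are at most $(2m+1)^{2h}$ popular traces. The pairs are ordered uniformly and independently, so each trace causes $\mathcal{E}$ with probability at most $2^{-\varepsilon m/2}$. For large $m$ this gives $\Pr[\mathcal{E}]<1/2$, a contradiction.
\end{proof}

\subsection{Finding non-touching stars}

A \emph{mass} is an outer measure $\mu$ with $\mu(N[v])\le1$ for every vertex $v$. In the next proof we trim balls to a hierarchy of sizes and then join them in order. This idea comes from the work of Chudnovsky, Scott, Seymour, and Spirkl on pure pairs~\cite{CSSS}.

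\begin{lemma}\label{lem:masses}
For every graph $H_0$ and every $M\ge1$ there is $Q$ with the following property. Let $G$ be $H_0$-induced-minor-free, with masses $\mu,\mu'$ such that $\mu(V(G)),\mu'(V(G))\ge Q$. Then there are $Y,A,B\subseteq V(G)$ with $\mu(A),\mu'(B)\ge M+|Y|$ such that $G-N[Y]$ has no $A$--$B$ path of length at most $3$.
\end{lemma}
\begin{proof}
We may assume that $H_0$ has $m\ge1$ edges, which we identify with $1,\dots,m$. Put $\rho_e=132+6e$ for $e\ge0$, and $s=|V(H_0)|+m(2\rho_m+141)$. For $e=m,\dots,1$ define
\[
\sigma_e=s+2\sum_{f>e}(\theta_f+1),\qquad \theta_e=M+2\sigma_e .
\]
Let $\theta=|V(H_0)|(\theta_1+1)$, let $Q$ be sufficiently large, and suppose that the conclusion fails.

\begin{claim}\label{clm:short}
Let $|Y|\le\theta$. Any two sets of $\mu$-mass at least $M+|Y|$ are joined by a path of length at most $6$ in $G-N[Y]$. Moreover, $G-N[Y]$ has a ball of radius $66$ and $\mu$-mass more than $\theta$.
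\end{claim}
\begin{claimproof}
Put $M'=M+|Y|$. If $\mu(A)\ge M'$, then the vertices of $G$ that cannot be reached from $A$ by a path of length at most $3$ in $G-N[Y]$ have $\mu'$-mass less than $M'$. Two such exceptional sets do not cover $V(G)$, which proves the first statement.

Some component $C$ of $G-N[Y]$ has $\mu(C)\ge M'$. Otherwise, a union of components would have $\mu$-mass between $M'$ and $2M'$, and together with its complement it would violate the first statement. That statement also gives $\mu(V(G)\setminus C)<M'$, so $\mu(C)\ge Q-M'$. Apply Theorem~\ref{thm:drsw} to $G[C]$ with $r=6$. For large $Q$ its second outcome is impossible, and its first outcome is the required ball.
\end{claimproof}

For $e\ge0$ and $S\subseteq V(G)$, define
\[
\nu_e(S)=\min_{Y\subseteq V(G)}\Big(|Y|+\mu\big(B_{G-N[Y]}(S\setminus N[Y],\rho_e)\big)\Big).
\]
Taking unions of minimizers shows that $\nu_e$ is subadditive, and taking $Y=\{v\}$ shows that $\nu_e(N[v])\le1$. Thus each $\nu_e$ is a mass. Also $\mu\le\nu_0\le\nu_1\le\cdots$.

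\medskip\noindent\textbf{Step 1: The vertices of $H_0$.}
We choose pairwise non-touching sets $F_v$, $v\in V(H_0)$, with $\theta_1\le\nu_0(N[F_v])\le\theta_1+1$. Let $S$ be the closed neighborhood of the sets chosen so far, and let $Y$ attain $\nu_0(S)\le\theta$. The ball from Claim~\ref{clm:short} has a vertex at distance more than $\rho_0=132$ from $S$ in $G-N[Y]$, so it avoids $S$. Order this ball by distance from its center $z_v$, and let $F_v$ be the shortest prefix with $\nu_0(N[F_v])\ge\theta_1$.

For each edge $e$ incident with $v$, let $F_{v,e}$ be the shortest prefix of $F_v$ with $\nu_e(N[F_{v,e}])\ge\theta_e$. This value is at most $\theta_e+1$. Every vertex of $F_{v,e}$ is joined to $z_v$ by a path of length at most $66$ inside $F_{v,e}$; call such a path a \emph{leg}.

\medskip\noindent\textbf{Step 2: The edges of $H_0$.}
For $e=1,\dots,m$ in turn, where $e=uv$, we choose a connected set $P_e$ of at most $2\rho_e+7$ vertices, together with a leg in $F_{u,e}$ and a leg in $F_{v,e}$ that both touch $P_e$. Let $S$ be the closed neighborhood of the union of all centers, all legs and sets $P_f$ chosen earlier, and all sets $F_{x,f}$ with $f>e$. Then $\nu_{e+1}(S)\le\sigma_e$. Let $Y$ attain this value, and let $E=B_{G-N[Y]}(S\setminus N[Y],\rho_{e+1})$. For $x\in\{u,v\}$, the set
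\[
A_x=B_{G-N[Y]}(N[F_{x,e}]\setminus N[Y],\rho_e)\setminus E
\]
has $\mu$-mass at least $\theta_e-|Y|-\mu(E)\ge M+\sigma_e\ge M+|Y|$. By Claim~\ref{clm:short}, a path of length at most $6$ joins $A_u$ to $A_v$ in $G-N[Y]$. Extend it in $G-N[Y]$, by at most $\rho_e$ steps at each end, to a walk from $N[F_{u,e}]$ to $N[F_{v,e}]$. Let $P_e$ be the vertex set of this walk. All of $P_e$ is within distance $\rho_e+6=\rho_{e+1}$ of a vertex outside $E$, so $P_e$ avoids $S$. Now choose the two legs.

Let $C_v\subseteq F_v$ consist of $z_v$ and the legs chosen at $v$. By construction, $P_e$ touches no center, no other set $P_f$, and no leg chosen for another edge. So Observation~\ref{obs:model} yields $H_0$, a contradiction.
\end{proof}

For a family $\cS$ of nonempty vertex sets, let $\tau(\cS)$ be the least size of a set $X$ such that $N[X]$ meets every member of $\cS$.

\begin{lemma}\label{lem:families}
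For every graph $H_0$ and all $b,t\ge1$ there is $q$ with the following property. Let $G$ be $H_0$-induced-minor-free, and let $\cS$ be a family of nonempty sets, each a union of at most $b$ stars. If $\tau(\cS)>q$, then there are $\cS_1,\dots,\cS_t\subseteq\cS$ with $\tau(\cS_i)\ge t$ such that no member of $\cS_i$ touches a member of $\cS_j$ for $i\ne j$.
\end{lemma}
\begin{proof}
Write each member as a union of exactly $b$ numbered stars, allowing repetitions. Start with $\cS_1=\dots=\cS_t=\cS$. We perform one step for each choice of $i<j$ and $a,a'\in[b]$.

Let $\mu(S)$ be the value of $\tau$ on those members of $\cS_i$ whose $a$-th center lies in $S$. Define $\mu'$ likewise from $\cS_j$ and $a'$. Both are masses. Given $M$, if $\tau(\cS_i)$ and $\tau(\cS_j)$ are large enough, Lemma~\ref{lem:masses} provides $Y,A,B$. Keep the members of $\cS_i$ that avoid $N[Y]$ and have their $a$-th center in $A$. Keep the members of $\cS_j$ that avoid $N[Y]$ and have their $a'$-th center in $B$. Both families still have $\tau\ge M$. No $a$-th star in $\cS_i$ now touches an $a'$-th star in $\cS_j$, because their centers would be at distance at most $3$ in $G-N[Y]$.

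There are fewer than $b^2t^2$ steps. Choosing the values of $M$ backwards, ending with $M=t$, determines $q$.
\end{proof}

\section{An induced Menger theorem}\label{sec:menger}

In this section $p$ is fixed, and constants may depend on it. The graph $G$ comes with pairs $(A_1,B_1),\dots,(A_p,B_p)$ of vertex sets and with a geodesic $P$, which may be empty. When passing to an induced subgraph, we restrict the pairs to it.

A \emph{demand path} of \emph{type} $i$ is a path from $A_i$ to $B_i$. A \emph{cut} of type $i$ is a set that meets all demand paths of type $i$, and a \emph{cut} is a cut of some type. For a function $\omega$ from $V(G)$ to the positive integers, put
\[
\kappa(G)=\min\{|X| : N[X]\text{ is a cut}\},\qquad
\lambda_r(G,\omega)=\min\{\omega(X) : B(X,r)\text{ is a cut}\}.
\]
We prove the following strengthening of Theorem~\ref{thm:menger}.

\begin{theorem}\label{thm:linkage}
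There is $K$ such that every $G\in\cG$ with $\kappa(G)\ge K$ has pairwise non-touching demand paths $Q_1,\dots,Q_p$ of types $1,\dots,p$ for which $G[P\cup Q_1\cup\dots\cup Q_p]$ has maximum degree at most $5$.
\end{theorem}

\subsection{Graphs with no cut made of few balls}

\begin{lemma}\label{lem:partitions}
For all $j,r\ge0$ there is $R$ such that every $G\in\cG$ has a list of $(j+1)^{\delta+1}$ vertex partitions with the following properties. All parts are connected and have diameter at most $R$ in $G$. For any $j$ balls of radius $r$, some partition in the list has each of these balls inside a part.
\end{lemma}
\begin{proof}
Put $L=j(2r+1)$ and take $U_0,\dots,U_\delta$ from Theorem~\ref{thm:asdim} at scale $2L+1$. For every choice of thresholds $\theta_0,\dots,\theta_\delta\in\{0,2r+1,\dots,j(2r+1)\}$, group the vertices $v$ by the set $\{a:\dist(v,U_a)\le\theta_a\}$, and split each group into components. A part that meets $U_a$ lies within distance $L$ of $U_a$. Being connected, it lies within distance $L$ of a single $(2L+1)$-component of $U_a$. So we can take $R=\varphi(2L+1)+2L$. For each $a$, a ball of radius $r$ is split by at most one of the $j+1$ possible values of $\theta_a$. Hence some choice of thresholds splits none of the $j$ given balls.
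\end{proof}

A \emph{$(j,r)$-witness} for $\omega$ is a family of demand paths such that, for every type and every $X$ with $\omega(X)\le j$, some member of that type avoids $B(X,r)$.

\begin{lemma}\label{lem:witness}
For all $j,r\ge0$ there is $R$ such that if $G\in\cG$ and $\lambda_R(G,\omega)>j$, then there is a $(j,r)$-witness for $\omega$ with at most $p(j+1)^{\delta+2}$ paths.
\end{lemma}
\begin{proof}
Fix a type and a partition from Lemma~\ref{lem:partitions}. Contract the parts, and give each part a capacity equal to the least value of $\omega$ on it. Every cut in the quotient has capacity more than $j$. By Menger's theorem with capacities, $G$ has $j+1$ demand paths of this type such that the number of them meeting any part is at most its capacity. Collect these paths over all types and partitions.

If $\omega(X)\le j$, then $|X|\le j$. In one of the partitions, $B(X,r)$ is covered by the parts that meet $X$. These have total capacity at most $j$, so a collected path of each type avoids them.
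\end{proof}

Note that the size of the witness does not depend on $r$. The next lemma shortens paths one partition at a time, in the manner of Korhonen's sparsification~\cite{Korhonen}.

\begin{lemma}\label{lem:straight}
For every $\rho$ there is $R$ with the following property. Given demand paths $Q_1,\dots,Q_c$ in $G\in\cG$, there are demand paths $Q'_i\subseteq B_G(Q_i,R)$ of the same types such that $F=G[P\cup\bigcup_iQ'_i]$ satisfies
\[
|B_F(v,s)|\le(2s+1)\big(1+|\{i:\dist_G(v,Q_i)\le R\}|\big)
\qquad\text{for all }v\in V(F)\text{ and }s\le\rho .
\]
\end{lemma}
\begin{proof}
Let $\cP_1,\dots,\cP_m$ and $R_0$ come from Lemma~\ref{lem:partitions} with $j=1$ and $r=\rho$, and put $R=mR_0+\rho$. Let $F_0=G[P\cup\bigcup_iQ_i]$. In step $a\in[m]$, the \emph{host} of a current path is the restriction of $F_{a-1}$ to the parts of $\cP_a$ that the path meets. Replace each path by a shortest demand path of its type in its host. Let $F_a$ be induced by $P$ and the new paths, and let $F=F_m$. Each step moves a path by at most $R_0$.

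Given $v$ and $s$, choose $a$ such that $B_G(v,\rho)$ lies in a part of $\cP_a$. If a path chosen in step $a$ meets $B_{F_{a-1}}(v,s)$, then its host contains this ball, so the path has at most $2s+1$ vertices in it. The original version of such a path is within distance $R$ of $v$. The geodesic $P$ also has at most $2s+1$ vertices in the ball. Finally, $B_F(v,s)\subseteq V(F_a)\cap B_{F_{a-1}}(v,s)$.
\end{proof}

\begin{lemma}\label{lem:degree}
For every $k$ there is $R$ with the following property. If $G\in\cG$ has no cut that is a union of at most $2k$ balls of radius $R$, then some induced subgraph $J\supseteq P$ has maximum degree at most $6p+2$ and has no cut of size at most $k$.
\end{lemma}
\begin{proof}
Let $R_1$ be given by Lemma~\ref{lem:straight} for $\rho=1$, and let $c=p(2k+1)^{\delta+2}+1$. Let $L$ be an even integer, large in terms of $c$ and $R_1$. Let $R_2$ be given by Lemma~\ref{lem:straight} for $\rho=7L$. For suitable $R$, Lemma~\ref{lem:witness} gives a $(2k,R_2+2L)$-witness for $\omega\equiv1$. Lemma~\ref{lem:straight} turns it into an induced subgraph $F\supseteq P$ with $|B_F(v,s)|\le c(2s+1)$ for $s\le7L$, in which no $2k$ balls of radius $2L$ form a cut. From now on, distances are measured in $F$.

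We partition $F$ by random shifts, as in~\cite{MPX}. Let $Z$ be a maximal set of vertices at pairwise distance more than $L$. Draw independent uniform $\xi_z\in[0,L]$ for $z\in Z$, and assign each vertex $v$ to the $z$ that minimizes $\dist(v,z)+\xi_z$. Almost surely there are no ties. The part of $z$ lies in $B(z,2L)$. It is connected or empty, since it contains every shortest path from one of its vertices to $z$.

Call a triple $\{x,y,z\}\subseteq Z$ \emph{bad} if some ball $B(v,R_1)$ meets the parts of all three. In that case $x,y,z\in B(v,3L)$, and the three values $\dist(v,\cdot)+\xi_{\cdot}$ differ by at most $2R_1$. There are at most $7cL$ candidates for $v$, so a triple is bad with probability at most $7cL(4R_1/L)^2$. More precisely, this bounds the probability of the stated necessary condition, which depends only on $\xi_x,\xi_y,\xi_z$. That condition can hold only for triples of diameter at most $6L$.

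Each $x\in Z$ has at most $30c$ vertices of $Z$ within distance $6L$. Indeed, if there are at least two, their balls of radius $L/2$ are disjoint, have at least $L/2$ vertices each, and lie in $B(x,7L)$. So each of our events shares a variable with at most $3(30c)^2$ others. For large $L$, the Lov\'asz Local Lemma gives an outcome in which every ball of radius $R_1$ meets at most two parts.

No union of $2k$ parts is a cut of $F$. By Menger's theorem in the quotient, for each type there are $2k+1$ demand paths in $F$ of which no two meet the same part. Every vertex is within distance $R_1$ of at most two of these paths of each type. Apply Lemma~\ref{lem:straight} in $F$, with $\rho=1$, to all these paths, and call the result $J$. Closed neighborhoods in $J$ have size at most $3(2p+1)$. Every vertex lies on at most two of the $2k+1$ new paths of each type, so $k$ vertices cannot form a cut.
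\end{proof}

\subsection{Lowering degrees in many places at once}

\begin{lemma}\label{lem:thin}
For all $d,r$ there is $\Delta$ with the following property. Let $G\in\cG$ be partitioned into connected \emph{cells}, each touching at most $d$ others. Let $S\subseteq V(G)$ have at most $d$ vertices in each cell, and let $\cQ$ be a family of at most $d$ demand paths. Then there is an induced subgraph $G'\supseteq S\cup P$ such that
\begin{enumerate}[(a)]
\item every vertex of $B_{G'}(S,r)$ has degree at most $\Delta$ in $G'$;
\item for every $Q\in\cQ$, the graph $G'$ has a demand path of the same type inside $N_G[Q]$;
\item $\kappa(G')\ge\kappa(G)/\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $H,p,d,r$. The \emph{cell distance} of two vertices is the distance between their cells in the quotient of $G$. It is at most their distance in any subgraph of $G$. A set is \emph{$t$-close} to $v$ if all its vertices are at cell distance at most $t$ from $v$. A set is \emph{sparse} if it has boundedly many vertices in each cell. For bounded $t$, only boundedly many vertices of a sparse set are $t$-close to any given vertex.

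Call an induced subgraph $F$ \emph{anchored} if there are a sparse set $Z\subseteq V(F)$ and a bounded $t$ such that each $v\in V(F)$ satisfies one of the following: some $v$--$Z$ path in $F$ is $t$-close to $v$, or the component of $v$ in $F$ is $t$-close to $v$. The graph $G$ is anchored, with $t=0$ and one vertex of $Z$ in each cell.

\begin{claim}\label{clm:select}
Let $F$ be anchored and let $Y,U\subseteq V(F)$ be sparse. Then there is a sparse set $U'\supseteq Y\cup U$ such that $F'=F-(N_F[Y]\setminus U')$ is anchored and $\kappa(F)\le C\kappa(F')$ for a bounded $C$.
\end{claim}
\begin{claimproof}
All neighborhoods and paths are taken in $F$. Let $Z,t$ show that $F$ is anchored, and let $T$ come from Lemma~\ref{lem:ports}. Put $\sigma=2t+6$, $s=T\sigma$, and $\ell=s+t+3$.

\medskip\noindent\textbf{Step 1: New anchors.}
We find a sparse set $Z'\supseteq Z$ with the following property.
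\begin{itemize}
\item[($*$)] If a path of $F-N[Y]$ starts at $v$ and reaches cell distance $s$ from $v$, then some $v$--$Z'$ path is $(s+t+1)$-close to $v$ and avoids $N[Y]$, except possibly at its last vertex.
\end{itemize}
Fix a cell $\Gamma$, and let $W$ consist of the vertices of $F$ at cell distance at most $s+t$ from $\Gamma$. A \emph{line} is a component of $F[W\setminus N[Y]]$ that meets $\Gamma$, reaches cell distance $s$ from $\Gamma$, and avoids $Z$.

Let $L$ be a line and $a\in[T]$. Choose $v_a\in L$ at cell distance exactly $a\sigma$ from $\Gamma$. As $L$ is not $t$-close to $v_a$, some $v_a$--$Z$ path is $t$-close to $v_a$. This path stays in $W$ and leaves $L$, so its first vertex outside $L$ lies in $N[y_a]$ for some $y_a\in Y$. The vertex $y_a$ is $(t+1)$-close to $v_a$. Hence $y_1,\dots,y_T$ are at pairwise distance at least $\sigma-2t-2=4$, and the stars $N[y_a]$ are pairwise non-touching. All of them touch $L$.

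For our fixed $\Gamma$, boundedly many tuples $(y_1,\dots,y_T)$ arise. For each tuple, apply Lemma~\ref{lem:ports} to the lines that produced it, each line forming its own class. Add to $Z$ the resulting set of at most $T$ vertices, and one vertex from each of the at most $T$ lines not touching that set. Doing this for every $\Gamma$ gives a sparse set $Z'$. To check ($*$), let $\Gamma$ be the cell of $v$. The component of $F[W\setminus N[Y]]$ containing $v$ reaches cell distance $s$ from $\Gamma$. So it meets $Z$ or is a line, and in both cases it touches $Z'$.

\medskip\noindent\textbf{Step 2: The set $U'$.}
A \emph{target} is a single vertex of $Y\cup Z'$ or one of the $2p$ sets $A_i,B_i$. A \emph{detour} from $y\in Y$ is a path from $y$ to a target that is $\ell$-close to $y$ and has at most four vertices in $N[Y]$. For each $y$ and each target, select one detour if there is any. Let $U'$ consist of $Y\cup U\cup Z'$ and the vertices of $N[Y]$ on selected detours. Each $y$ has detours to boundedly many targets, so $U'$ is sparse. All selected detours lie in $F'$.

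The graph $F'$ is anchored by $U'$ and $s+t+1$. Indeed, let $v\in V(F')\setminus U'$, and let $L$ be the component of $F-N[Y]$ containing $v$. If $L$ reaches cell distance $s$ from $v$, use ($*$). Otherwise $L$ is $s$-close to $v$, and it either has a neighbor in $U'$ or is a component of $F'$.

\medskip\noindent\textbf{Step 3: Rerouting.}
Let $X\subseteq V(F')$, and let $Y_X$ consist of the vertices of $Y$ at cell distance at most $\ell+1$ from $X$. Then $|X\cup Y_X|\le C|X|$ for a bounded $C$. Let $Q$ be a demand path of $F$ that avoids $N[X\cup Y_X]$. It suffices to find a demand path of the same type in $F''=F'-N[X]$.

We may assume that $Q$ meets $N[Y]$. For each $u\in Q\cap N[Y]$, choose $y(u)\in Y\cap N[u]$. Then $y(u)\notin Y_X$, so every path of $F'$ that is $\ell$-close to $y(u)$ lies in $F''$. In particular, if there is a detour from $y(u)$ to a target, then $y(u)$ is connected to that target in $F''$.

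Let $u,u'$ be consecutive vertices of $Q\cap N[Y]$ along $Q$, and let $I$ be the part of $Q$ strictly between them. Suppose first that $I$ is empty or is $(s-1)$-close to one of its ends. Then the walk $y(u),u,I,u',y(u')$ contains a detour between $y(u)$ and $y(u')$, so these vertices are connected in $F''$. Otherwise, let $v$ be the end of $I$ next to $u$. By ($*$), a path of $F''$ joins $v$ to some $z\in Z'$, and prepending $y(u),u$ to this path gives a detour from $y(u)$ to $z$. So $y(u)$ is connected to $v$ in $F''$. The same holds at the other end of $I$, and $I$ lies in $F''$. Again $y(u)$ and $y(u')$ are connected in $F''$.

The part of $Q$ before its first vertex in $N[Y]$ and the part after its last such vertex are treated in the same way, with $A_i$ or $B_i$ as the target in the first case. Concatenating these connections gives the required demand path.
\end{claimproof}

We apply the claim $r+1$ times, starting with $G_0=G$. Let $Y_a=B_{G_a}(S,a)$. The graph $G_{a+1}$ is obtained from $G_a$ by Claim~\ref{clm:select}, with $Y=Y_a$ and a set $U$ specified below. The set $Y_0=S$ is sparse. Inductively, $S\subseteq V(G_{a+1})$, and $Y_{a+1}$ is sparse because it lies in $N_{G_a}[Y_a]\cap V(G_{a+1})$.

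For $Q\in\cQ$, put $E_a(Q)=N_G[Q]\cap\bigcup_{a'<a}Y_{a'}$. We maintain that $G_a$ has a demand path of the type of $Q$ inside $Q\cup E_a(Q)$. In step $a$, let $Q'$ be a shortest demand path of this type in the restriction of $G_a$ to $Q\cup E_{a+1}(Q)$. The set $Q'\cap N[Y_a]$ is sparse. Indeed, $E_{a+1}(Q)$ is sparse, and if $y\in Y_a$ and $N[y]$ meets $Q$, then $y\in E_{a+1}(Q)$, so $N[y]$ has at most three vertices of $Q'$. Likewise $P\cap N[Y_a]$ is sparse, since $P$ is a geodesic. Let $U$ be the union of these sets. Then $P$ and all paths $Q'$ survive in $G_{a+1}$.

Let $G'=G_{r+1}$. Properties (b) and (c) hold by construction. A vertex of $B_{G'}(S,r)$ lies in $Y_r$, so its neighbors in $G'$ belong to a sparse set. This gives (a).
\end{proof}

\subsection{From neighborhoods to balls}

The cells for Lemma~\ref{lem:thin} come from a form of Marx's anti-isolation lemma (see~\cite{PW}). We include a short proof, valid in all graphs. A \emph{minimal cut} is a set that is, for some $i$, an inclusion-wise minimal cut of type $i$.

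\begin{lemma}\label{lem:anti}
For every $n$ there is $d$ with the following property. Let $C$ be a connected set and let $S\subseteq N[C]\setminus C$. If each $v\in S$ belongs to a minimal cut $S_v$ of size at most $n$ that avoids $C$, then $|S|\le d$.
\end{lemma}
\begin{proof}
Suppose that $S$ is very large. By passing to a subset and using symmetry, we may assume that all $S_v$ are minimal of the same type $i$, and that the component of $G-S_v$ containing $C$ avoids $B_i$. As $|S_v|\le n$, we may also assume that $u\notin S_v$ for distinct $u,v\in S$.

By minimality, there is a $v$--$B_i$ path $P_v$ that meets $S_v$ only in $v$. For $u\ne v$, the vertex $u$ lies in the component of $G-S_v$ containing $C$, so $P_u$ meets $S_v$. Let $f(u,v)$ be its first vertex in $S_v$. Order $S$, number the vertices of each $S_v$, and color each pair $u<v$ by the numbers of $f(u,v)$ and $f(v,u)$. Ramsey's theorem gives $a<b<c$ with $f(a,c)=f(b,c)$ and $f(b,a)=f(c,a)$.

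The roles of $a$ and $c$ are symmetric, so assume that $P_b$ reaches $x=f(b,c)$ no later than $f(b,a)$. The vertex $x$ lies on $P_a$, and $x\ne a$ because $a\notin S_c$. Follow $P_b$ up to $x$, and then follow $P_a$ to $B_i$. This walk joins $b$ to $B_i$ in $G-S_a$, a contradiction.
\end{proof}

Let $\omega^G_\Delta(v)=2$ if $v$ has degree at most $\Delta$ in $G$, and let $\omega^G_\Delta(v)=1$ otherwise. Lowering degrees can therefore make a cut more expensive. The next lemma is one round of the reduction. It is important that $R$ does not depend on $\Delta$.

\begin{lemma}\label{lem:round}
For all $k,r\ge1$ there is $R$ such that for every $\Delta$ there is $\Delta'\ge\Delta$ with the following property. If $G\in\cG$ satisfies $\lambda_R(G,\omega^G_\Delta)\ge k$ and $\kappa(G)>\Delta'$, then some induced subgraph $G'\supseteq P$ satisfies
\[
\lambda_r(G',\omega^{G'}_{\Delta'})\ge k+1\qquad\text{and}\qquad\kappa(G')\ge\kappa(G)/\Delta'.
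\]
\end{lemma}
\begin{proof}
Let $r_1$ be the radius that Lemma~\ref{lem:witness} requires for a $(k,r+1)$-witness, and put $\rho=2r_1+r+1$. Choose $R\ge3r_1$ at least as large as the radius required for a $(k-1,r+1+2\rho)$-witness. Put $n=k(\Delta+1)^{r_1}$; we will take $\Delta'\ge n$. Write $\omega=\omega^G_\Delta$, and call a vertex \emph{big} if $\omega(v)=1$ and \emph{small} otherwise.

Call a set $X$ \emph{tight} if $\omega(X)\le k$ and $B(X,r_1)$ is a cut. A tight set has the following properties.
\begin{enumerate}[(T1)]
\item Its vertices are at pairwise distance more than $2r_1$.
\item No big vertex of $G$ is within distance $2r_1$ of a small vertex of $X$.
\item It contains a big vertex.
\end{enumerate}
If (T1) or (T2) failed, we could drop a vertex of $X$, or replace a small vertex by a big one, and obtain $\lambda_{3r_1}(G,\omega)<k$. By (T2), for each small $x\in X$ the ball $B(x,r_1)$ consists of at most $(\Delta+1)^{r_1}$ small vertices. So (T3) follows from $\kappa(G)>n$.

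Let $\cF$ be a maximal family of tight sets in which big vertices of different members are at distance more than $2r_1$. Call the big vertices of its members \emph{hubs}. By maximality and (T3), every tight set has a big vertex within distance $2r_1$ of a hub.

\begin{claim}\label{clm:cells}
The graph $G$ has a partition into connected cells such that each cell contains at most one hub and touches a number of cells bounded in terms of $n$ and $\Delta$.
\end{claim}
\begin{claimproof}
The balls of radius $r_1$ around hubs are pairwise disjoint. By (T2), they also avoid the balls of radius $r_1$ around small vertices of tight sets. Contract each ball around a hub into that hub. Call the resulting graph $G^*$, and equip it with the images of the sets $A_i,B_i$. A set is a cut of $G^*$ exactly when its preimage is a cut of $G$.

For $X\in\cF$, the image of $B(X,r_1)$ has at most $n$ vertices and contains a minimal cut $S_X$. Every hub $z\in X$ lies in $S_X$, since $B(X\setminus\{z\},r_1)$ is not a cut. Put $\Sigma=\bigcup_{X\in\cF}S_X$. For $z\in\Sigma$, let $C_z$ consist of $z$ and all components of $G^*-\Sigma$ adjacent to $z$.

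Each $C_z$ has boundedly many neighbors. Indeed, by Lemma~\ref{lem:anti} every component of $G^*-\Sigma$ has boundedly many neighbors. This settles the case where $z$ is not a hub, as then $z$ has degree at most $\Delta$. If $z$ is a hub, it lies in exactly one cut $S_X$. The connected set $C_z$ avoids all the other chosen cuts, so Lemma~\ref{lem:anti} bounds the number of its neighbors outside $S_X$.

Create a cell for each $z\in\Sigma$. Add each component of $G^*-\Sigma$ to the cell of one of its neighbors, or make it a cell if it has none. If the cells of distinct $z,z'\in\Sigma$ touch, then $z'$ is a neighbor of $C_z$. Undoing the contractions completes the proof.
\end{claimproof}

We now choose two witnesses. The first records that cuts cost at least $k$. Start with a $(k-1,r+1+2\rho)$-witness for $\omega$ from Lemma~\ref{lem:witness}. Replace each of its paths $Q$ by a shortest demand path of the same type in the subgraph induced by $Q$ and all balls $B(z,\rho)$ that meet $Q$, where $z$ is a hub. The new path lies in $B(Q,2\rho)$, so we obtain a $(k-1,r+1)$-witness $\cQ_1$ for $\omega$.

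Let $S$ be the set of vertices on paths of $\cQ_1$ that are within distance $\rho$ of a hub. Each such vertex lies in one of the balls used for its path, and each of those balls has at most $2\rho+1$ vertices of that path. By Claim~\ref{clm:cells}, a cell meets boundedly many balls $B(z,\rho)$ around hubs. So $S$ has boundedly many vertices in each cell.

The second witness records that cuts of cost $k$ come near hubs. Let $\omega'(v)=k+1$ if $v$ is big and within distance $2r_1$ of a hub, and let $\omega'(v)=\omega(v)$ otherwise. By the choice of $\cF$, we have $\lambda_{r_1}(G,\omega')>k$. Let $\cQ_2$ be a $(k,r+1)$-witness for $\omega'$ from Lemma~\ref{lem:witness}.

Apply Lemma~\ref{lem:thin} to the cells, the set $S$, the family $\cQ_1\cup\cQ_2$, and the radius $r+1$. We get $G'$ and a constant $\Delta'$, which we may assume is at least $\max(n,\Delta)$. It remains to bound $\lambda_r$. Write $\omega''=\omega^{G'}_{\Delta'}$, and note that $\omega''\ge\omega$ on $V(G')$. Suppose that $\omega''(X)\le k$ and that $B_{G'}(X,r)$ is a cut of type $i$ in $G'$.

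By Lemma~\ref{lem:thin}(b), the set $B_G(X,r+1)$ meets every path of type $i$ in $\cQ_1\cup\cQ_2$. Hence $\omega(X)\ge k$ and $\omega'(X)>k$. It follows that $\omega(X)=\omega''(X)=k$, and that some big $x\in X$ is within distance $2r_1$ of a hub.

Since $\omega(X\setminus\{x\})=k-1$, some $Q\in\cQ_1$ of type $i$ avoids $B_G(X\setminus\{x\},r+1)$. The path inside $N_G[Q]$ given by Lemma~\ref{lem:thin}(b) must therefore contain a vertex $v\in B_{G'}(x,r)$. Choose $u\in Q\cap N_G[v]$. Then $u$ is within distance $\rho$ of a hub, so $u\in S\subseteq V(G')$. Thus $x\in B_{G'}(S,r+1)$, and Lemma~\ref{lem:thin}(a) gives $\omega''(x)=2>\omega(x)$. This contradicts $\omega''(X)=\omega(X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linkage}}

\begin{proof}
We first show that for all $k,r\ge1$ there is $\Delta$ such that every $G\in\cG$ with $\kappa(G)>\Delta$ has an induced subgraph $G'\supseteq P$ with
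\begin{equation}\label{eq:rounds}
\lambda_r(G',\omega^{G'}_\Delta)\ge k\qquad\text{and}\qquad\kappa(G')\ge\kappa(G)/\Delta.
\end{equation}
For $k=1$, take $G'=G$. To pass from $k$ to $k+1$, take $R$ from Lemma~\ref{lem:round}, use the induction hypothesis for $k$ and $R$, and then apply that lemma. The product of the two constants works, since $\omega^{G'}_\Delta$ is nondecreasing in $\Delta$.

By Theorem~\ref{thm:korhonen}, there is $t$ such that every graph in $\cG$ of maximum degree at most $6p+2$ has a tree decomposition with bags of size at most $t$. Put $k_0=pt(6p+3)^2$, and let $R$ be given by Lemma~\ref{lem:degree} for $k_0$. If $\kappa(G)$ is large enough, then \eqref{eq:rounds} with $k=4k_0+1$ and $r=R$ gives a subgraph in which no $2k_0$ balls of radius $R$ form a cut. Lemma~\ref{lem:degree} then gives an induced subgraph $J\supseteq P$ of maximum degree at most $6p+2$ with no cut of size at most $k_0$.

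We select paths in $J$ by the usual Erd\H{o}s--P\'osa argument for bounded treewidth~\cite{RS}. Root a tree decomposition of $J$ with bags of size at most $t$. The \emph{top} of a demand path $Q$ is the node closest to the root whose bag meets the connected set $B_J(Q,2)$. Repeat the following $p$ times. Among the demand paths $Q$ of unused types for which $B_J(Q,2)$ avoids all marked bags, choose one with the deepest top, and mark the bag of that top. A candidate always exists, since at most $k_0$ vertices are within distance $2$ of the marked bags.

The sets $B_J(Q,2)$ of the chosen paths are pairwise disjoint. Indeed, a later path has a top no deeper than an earlier one, so if their sets met, the later set would meet the bag marked for the earlier path. Thus the chosen paths are at pairwise distance at least $5$ in $J$.

Replace each chosen path $Q$ by a shortest demand path of its type in $J[Q\cup(P\cap N[Q])]$. The resulting paths $Q_1,\dots,Q_p$ are induced and at pairwise distance at least $3$ in $J$. A vertex of $Q_i\setminus P$ has at most two neighbors on $Q_i$ and at most three on $P$. A vertex of $P$ has at most two neighbors on $P$. If it has a neighbor in $Q_i\setminus P$, then $i$ is unique and the vertex belongs to the graph in which $Q_i$ is shortest, so it has at most three neighbors on $Q_i$. Hence the maximum degree is at most $5$.
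\end{proof}

\section{Dominated balanced separators}\label{sec:dbs}

\subsection{Heavy components and costs}

We use the cost function of Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, and Rz\k{a}\.zewski~\cite{CMPR}. In this section, a graph $G$ comes with weights $w\colon V(G)\to\mathbb{R}_{\ge0}$ and a number $W\ge w(V(G))$. We keep $W$ unchanged when passing to an induced subgraph. A set is \emph{heavy} if its weight exceeds $W/2$. Let $D(X)=D_G(X)$ be the heavy component of $G-N[X]$, or $\emptyset$ if there is none. For $X,A\subseteq V(G)$, put
\[
\cost_X(A)=\min\{|Z| : Z\subseteq V(G),\ D(X\cup Z)\cap A=\emptyset\},\qquad \cost=\cost_\emptyset .
\]
Any two heavy sets intersect, so a heavy connected set that avoids $N[X]$ is contained in $D(X)$. In particular, $D(X')\subseteq D(X)$ whenever $X\subseteq X'$. It follows that $\cost_X$ is a mass. Growing a connected set one vertex at a time, as in the Gy\'arf\'as path argument, gives the following.

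\begin{observation}\label{obs:grow}
If $F$ is connected and $c$ is an integer with $1\le c\le\cost_X(N[F])$, then some connected $F'\subseteq F$ has $\cost_X(N[F'])=c$.
\end{observation}

\begin{lemma}\label{lem:geodesic}
There is $c_0$ such that $\cost(N[P])\le c_0$ for every geodesic $P$ in every $G\in\cG$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:korhonen}, there is $t$ such that graphs in $\cG$ of maximum degree at most $5$ have tree decompositions with bags of size less than $t/2$. Let $K$ be given by Theorem~\ref{thm:linkage} for $p=\binom t2$, and put $c_0=4Kt$. Suppose that $\cost(N[P])>c_0$. Splitting $P$ greedily, we find disjoint subpaths $I_1,\dots,I_t$ with $\cost(N[I_a])=4K$.

Let $|X|<K$ and $X'=P\cap N[X]$. Then $|X\cup X'|<4K$, so for each $a$ the set $D(X\cup X')$ meets $N[u]$ for some $u\in I_a$. Such a vertex $u$ is not in $X'$, and hence $u\in D(X)$. So $D(X)$ meets every $I_a$. Therefore $\kappa(G)\ge K$ for the pairs $(I_a,I_b)$, $a<b$.

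Let $Q_{ab}$ be the paths given by Theorem~\ref{thm:linkage}. The $t$ connected sets $I_a\cup\bigcup_{b>a}Q_{ab}$ pairwise intersect, and no vertex lies in more than two of them. In any tree decomposition of $G[P\cup\bigcup Q_{ab}]$, some bag meets all these sets, and so has size at least $t/2$. This contradicts the choice of $t$.
\end{proof}

\subsection{Few stars touch all expensive sets}

\begin{lemma}\label{lem:interior}
There is $b$ such that every $G\in\cG$ has a set $X$ of at most $b$ vertices with the following property: $\cost(N[F])\le b$ for every connected set $F$ with $N[F]\subseteq D(X)$.
\end{lemma}
\begin{proof}
By Mader's theorem~\cite{Mader}, there is $d\ge2$ such that every graph of average degree at least $d/2$ contains $H$ as a minor. With $c_0$ from Lemma~\ref{lem:geodesic}, put
\[
n=2d^{c_0},\qquad q=c_0n^2,\qquad c_i=2^{n-i}(q+1)\ \text{ for }i\in[n],\qquad b=3c_1 .
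\]
Then $c_i>q+\sum_{j>i}c_j$ for $i\in[n]$. Suppose that no suitable $X$ exists. In particular, $D(X)\ne\emptyset$ whenever $|X|\le b$.

\medskip\noindent\textbf{Step 1: The roots.}
We construct connected sets $F_1,\dots,F_n$, called \emph{roots}, with pairwise disjoint closed neighborhoods. Writing $R_i=F_1\cup\dots\cup F_i$, we require that $\cost_{R_{i-1}}(N[F_i])=c_i$, and we let $Z_i$ attain this cost. By induction on $j$, these requirements imply:
\begin{equation}\label{eq:avoid}
\text{for $i\le j$, a heavy connected set avoiding $N[R_i\cup Z_{i+1}\cup\dots\cup Z_j]$ also avoids $N[R_j]$.}
\end{equation}
Suppose that $F_1,\dots,F_{i-1}$ are defined, and let $X=Z_1\cup\dots\cup Z_{i-1}$. As $|X|\le2c_1$, there is a connected set $F$ with $N[F]\subseteq D(X)$ and $\cost(N[F])>b$. By \eqref{eq:avoid}, the set $N[F]$ avoids $N[R_{i-1}]$, and $D(X\cup Z)\subseteq D(R_{i-1}\cup Z)$ for every $Z$. Hence $\cost_{R_{i-1}}(N[F])>b-|X|\ge c_i$. Observation~\ref{obs:grow} gives $F_i\subseteq F$. Put $R=R_n$.

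\begin{claim}\label{clm:attached}
For every $i\in[n]$ and every $X$ with $|X|\le q$, there is a heavy connected set that meets $N[F_i]$ and avoids $N[X]$ and all $N[F_j]$ with $j\ne i$.
\end{claim}
\begin{claimproof}
Let $X'=X\cup Z_{i+1}\cup\dots\cup Z_n$. Since $|X'|<c_i$, the set $D'=D(R_{i-1}\cup X')$ meets $N[F_i]$. Let $D''=D(R_i\cup X')$. By \eqref{eq:avoid}, it contains the nonempty set $D(X\cup Z_1\cup\dots\cup Z_n)$, and it avoids $N[R]$. As $D''$ is a component of $G[D'\setminus N[F_i]]$, some $u\in D'\cap N[F_i]$ has a neighbor in $D''$. The set $D''\cup\{u\}$ is as required.
\end{claimproof}

\medskip\noindent\textbf{Step 2: The links.}
We build a graph $\Gamma$ on $[n]$, one edge at a time. Each edge $ij$ has a \emph{link}: a path outside $R$ that touches $F_i$ and $F_j$, touches no other root, and touches no other link. Call $i$ and $F_i$ \emph{active} if $i$ has degree less than $d$ in $\Gamma$. We continue as long as more than $n/2$ roots are active. There are fewer than $n^2$ steps.

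At the start of step $t$, let $G_t$ be obtained from $G$ by deleting $N[F_i]$ for each inactive root, and $N[L]\setminus R$ for each link $L$. It contains all active roots. In each earlier step $s$, we will have chosen a set $X_s\subseteq V(G_s)$ of size at most $c_0$ such that $D_{G_s}(X_s)$ does not touch the link added in that step. We use the following consequence:
\begin{equation}\label{eq:active}
\text{if $i$ is active, $X\subseteq V(G_t)$, and $|X|\le c_0$, then $D_{G_t}(X)$ meets $N[F_i]$.}
\end{equation}
To see this, let $E$ be the set from Claim~\ref{clm:attached} for $i$ and $X\cup X_1\cup\dots\cup X_{t-1}$. If $s<t$ and $E$ lies in $G_s$, then $E\subseteq D_{G_s}(X_s)$, so $E$ lies in $G_{s+1}$. Hence $E$ lies in $G_t$, and therefore in $D_{G_t}(X)$.

The active vertices induce a subgraph of $\Gamma$ with more than $d^{c_0}$ vertices and maximum degree less than $d$. Choose two of them, $i$ and $j$, at distance at least $c_0$ in this subgraph. By \eqref{eq:active} with $X=\emptyset$, the graph $G_t$ has a geodesic $P$ from $N[F_i]$ to $N[F_j]$. Lemma~\ref{lem:geodesic}, applied in $G_t$, gives $X_t\subseteq V(G_t)$ with $|X_t|\le c_0$ such that $D_{G_t}(X_t)$ does not touch $P$.

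The set $N[X_t]$ meets at most $c_0$ roots, since their closed neighborhoods are disjoint. By \eqref{eq:active}, every other active root is contained in $D_{G_t}(X_t)$, and so does not touch $P$. Thus $P$ meets at most $c_0$ of the sets $N[F_a]$, all with $a$ active. By the choice of $i$ and $j$, the path $P$ visits two different sets $N[F_a]$ and $N[F_{a'}]$ consecutively such that $aa'\notin E(\Gamma)$. Let $L$ be the subpath between these visits. Its ends lie in $N[F_a]$ and $N[F_{a'}]$, and its interior avoids $N[R]$. It follows that $L$ avoids $R$. As $L$ lies in $G_t-R$, it touches no earlier link. Add the edge $aa'$ with link $L$.

When the process stops, at least $n/2$ vertices of $\Gamma$ have degree at least $d$. So $H$ is a minor of $\Gamma$. For each branch set, take the union of its roots and of the links of the edges inside it. For each edge of $H$, take one link between the two branch sets. By Observation~\ref{obs:model}, $H$ is an induced minor of $G$, a contradiction.
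\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let $T$ and $b$ be given by Lemmas~\ref{lem:ports} and~\ref{lem:interior}. Let $q$ be given by Lemma~\ref{lem:families} for $(H,b,T)$. Let $q'$ be given by the same lemma for $(H^\bullet,1,T+1)$, where $H^\bullet$ is $H$ with every edge subdivided once. Put
\[
c=q+b+1,\qquad k_H=c\,(T+b^Tq'+1).
\]
Let $G\in\cG$ and $W=w(V(G))$. Suppose, for a contradiction, that $D(X)\ne\emptyset$ whenever $|X|\le k_H$.

\medskip\noindent\textbf{Step 1: Non-touching systems of stars.}
For every $Y$ with $|Y|\le q$, apply Lemma~\ref{lem:interior} to $G_Y=G-N[Y]$. We get a set $X_Y\subseteq V(G_Y)$, which we may assume is nonempty. Put $O_Y=N_{G_Y}[X_Y]$. This is a union of at most $b$ stars, and it avoids $N[Y]$. So the family of all sets $O_Y$ has $\tau>q$. By Lemma~\ref{lem:families}, there are $Y_1,\dots,Y_T$ such that $O_{Y_1},\dots,O_{Y_T}$ are pairwise non-touching. Let $Y^*=\bigcup_i(Y_i\cup X_{Y_i})$. Then $|Y^*|\le cT$.

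Let $\cL_0$ be the family of connected sets $F\subseteq D(Y^*)$ with $\cost(N[F])=c$. Every $F\in\cL_0$ touches every $O_{Y_i}$. Otherwise, the closed neighborhood of $F$ in $G_{Y_i}$ would lie in $D(Y_i\cup X_{Y_i})$. Its cost in $G_{Y_i}$ would then be at most $b$, which gives $\cost(N[F])\le q+b<c$ in $G$.

\medskip\noindent\textbf{Step 2: Non-touching classes.}
Let $G^\circ$ be the graph whose vertices are the connected sets $F$ of $G$ with $\cost(N[F])\le c$, two of them being adjacent if they touch. All singletons are vertices of $G^\circ$. The graph $G^\circ$ is $H^\bullet$-induced-minor-free: given a model of $H^\bullet$, the unions of its branch sets would satisfy Observation~\ref{obs:model} for $H$ in $G$.

The set $\cL_0$ is not dominated by $b^Tq'$ vertices of $G^\circ$. Indeed, given that many vertices, there is a set $Z$ of at most $cb^Tq'$ vertices of $G$ such that $D(Z)$ touches none of them. The connected set $D(Y^*\cup Z)$ has cost more than $k_H-|Y^*\cup Z|\ge c$. By Observation~\ref{obs:grow}, it contains a member of $\cL_0$, and this member is not dominated.

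For each $F\in\cL_0$ and $i\in[T]$, choose $y_i\in X_{Y_i}$ such that $F$ touches the star $O_i=N_{G_{Y_i}}[y_i]$. There are at most $b^T$ possible tuples $(y_1,\dots,y_T)$. So for one of them, the family $\cL$ of sets with this tuple is not dominated by $q'$ vertices of $G^\circ$. Fix this tuple, and apply Lemma~\ref{lem:families} in $G^\circ$ to the family $\{\{F\}:F\in\cL\}$. We obtain $\cL_1,\dots,\cL_{T+1}\subseteq\cL$ such that members of different families do not touch in $G$, and no $\cL_j$ is dominated by $T$ vertices of $G^\circ$.

\medskip\noindent\textbf{Step 3: The contradiction.}
The stars $O_1,\dots,O_T$ are pairwise non-touching. Each member of $\cL$ touches all of them and avoids $N[\{y_1,\dots,y_T\}]$. Since singletons are vertices of $G^\circ$, for every set $U$ of at most $T$ vertices of $G$, each of the $T+1$ classes $\cL_j$ has a member that does not touch $U$. This contradicts Lemma~\ref{lem:ports}.

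Hence $D(X)=\emptyset$ for some $X$ with $|X|\le k_H$, and $N[X]$ is a balanced separator.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:main} and the hardness results of~\cite{BC,CMPR} settle the two planar induced minor conjectures in opposite directions. The structural one holds for every planar graph, while the algorithmic one fails already for some trees, unless $\mathsf{P}=\mathsf{NP}$.

Our constant $k_H$ is enormous, mainly because Lemmas~\ref{lem:thin} and~\ref{lem:round} are iterated. We have not tried to estimate it.

\begin{question}
Can $k_H$ be bounded by a polynomial in $|V(H)|$?
\end{question}

Planarity is necessary in Theorem~\ref{thm:menger}, as two crossing pairs in a grid show. This obstruction disappears when all pairs are equal. However, our proof uses the excluded induced minor in that case too, notably in Lemma~\ref{lem:ports} and through Theorem~\ref{thm:asdim}.

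\begin{question}
Does the induced Menger conjecture hold in all graphs?
\end{question}

\end{document}
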